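\documentclass[letterpaper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=32mm,right=32mm,bottom=27mm]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks[2]

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\dl}{\delta}
\newcommand{\Dl}{\Delta}
\newcommand{\eps}{\varepsilon}
\newcommand{\kk}{\kappa}
\newcommand{\om}{\omega}
\newcommand{\nb}{\nabla}
\newcommand{\ind}{\mathbf 1}
\newcommand{\jb}[1]{\langle #1\rangle}
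\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Symmetry breaking in the massive Schwinger model]
{Spontaneous symmetry breaking in the massive Schwinger model at $\theta=\pi$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the two-dimensional massive sine-Gordon measure with a vacuum angle $\theta$ for $0<\be^2\le 4\pi$. At $\be^2=4\pi$, this is the bosonized form of quantum electrodynamics with one massive fermion. We first show that circle averages of the field are pinned to the wells of the cosine. This rests on Cauchy's determinant when $\be^2=4\pi$, and a variational estimate for the imaginary Gaussian multiplicative chaos reduces $\be^2<4\pi$ to that case. We then prove Coleman's prediction (1976) that charge conjugation is spontaneously broken at $\theta=\pi$ when the fermion is heavy, with bounds uniform in the ultraviolet cutoff and in the volume. It follows that there is a finite critical mass ratio and that, for heavy fermions, the vacuum energy has a cusp at $\theta=\pi$.
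\end{abstract}

\maketitle

\section{Introduction}

\subsection{Massive Schwinger model}

We consider the Gibbs measure in two dimensions given formally by
\begin{equation}\label{formal}
d\rho_\theta(u)=\ZZ_\theta^{-1}\exp\bigg(-\frac12\int\big(|\nb u|^2+m^2u^2\big)dx
+2\mu^{2-\al}\int :\!\cos(\be u-\theta)\!:dx\bigg)du,
\end{equation}
where $m,\mu,\be>0$, $\theta\in\R$, and $\al=\frac{\be^2}{4\pi}$. When $\be^2=4\pi$, this is the bosonized form of the massive Schwinger model, that is, of quantum electrodynamics with one Dirac fermion of charge $e=\sqrt\pi\,m$ and mass proportional to $\mu$; see \cite{CJS,Col}. The electric field is $\frac{e}{2\pi}\be u$, and $\theta$ is the vacuum angle. Other values of $\be$ give the massive Thirring-Schwinger model \cite{FS}. Our aim is to prove that \eqref{formal} has a phase transition.

At $\theta=\pi$, the measure is invariant under the charge conjugation $u\mapsto-u$. Coleman \cite{Col} argued that this symmetry is unbroken for $\mu\ll m$, while for $\mu\gg m$ there are two vacua, with electric fields close to $\pm\frac e2$. In the latter regime the electric field should be a sawtooth function of $\theta$, with a jump at $\pi$. This picture is the standard example of spontaneous symmetry breaking at $\theta=\pi$ in a gauge theory, and it is supported by accurate numerics \cite{BSBH}. To our knowledge, it has not been proved for the continuum theory.

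The existing results on \eqref{formal} in infinite volume fall mainly into two groups. When $\mu/m$ is small, one can use cluster expansions \cite{FS}, the Polchinski equation \cite{BB}, or stochastic control \cite{Bar,GM}. In particular, Bauerschmidt and Bodineau \cite{BB} obtained a logarithmic Sobolev inequality, uniform in the volume, which excludes long-range order. When $\theta=0$, the correlation inequalities of Fr\"ohlich and Park \cite{FP} apply for every $\mu$. For the massless model at $\be^2=4\pi$, Bauerschmidt and Webb \cite{BW} proved the equivalence with free fermions and deduced that the field is localized; see also \cite{BMW}. Their bound passes to $m>0$ at $\theta=0$ by correlation inequalities. None of these results covers $\theta=\pi$ with $\mu/m$ large.

There are two obstacles in that regime. First, it is not semiclassical. For small $\be$, the potential is a deep double well, of the kind handled by the method of Glimm, Jaffe, and Spencer \cite{GJS}. For fixed $\be$, however, letting $\mu\to\infty$ is the same as letting $m\to0$, by scaling, and the barrier between neighboring wells remains of order one at the length scale $\mu^{-1}$. Second, the Coulomb gas expansion at $\theta=\pi$ has alternating signs, so the inequalities of \cite{FP} do not apply.

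Our starting point is the construction of the sine-Gordon measure by Oh, Robert, Sosoe, and Wang \cite{ORSW}, based on the variational method of Barashkov and Gubinelli \cite{BG}. The mechanism there is that a shift $H$ of the Gaussian field $Y$ only rotates the imaginary Gaussian multiplicative chaos:
\begin{equation}\label{rot}
:\!e^{i\be(Y+H)}\!:\ =\ e^{i\be H}:\!e^{i\be Y}\!:,
\end{equation}
so that the effect of $H$ is controlled by its Cameron-Martin energy. We use \eqref{rot} in two ways. A constant shift removes $\theta$ at a cost per unit area that depends neither on $\mu$ nor on the cutoff (Lemma \ref{LEM:shift}). The variational estimate of \cite{ORSW}, applied in small cells, allows us to integrate out the short scales and to compare every $\be^2<4\pi$ with $\be^2=4\pi$ (Lemma \ref{LEM:cell}).

\subsection{Main results}

We begin by fixing a regularization. Let $L>0$, let $N$ be a power of $2$, and set $\eps=L/N$. Let $\LL=(\Z+\frac12)^2$ and $\Lambda=\LL/N\Z^2$. We identify $u\in\R^\Lambda$ with the $L$-periodic function on $\R^2$ equal to $u_x$ on the square of side $\eps$ centered at $\eps x$. From now on, $\nb$ and $\Dl$ are the nearest-neighbor gradient and Laplacian with unit spacing, and $\|\cdot\|$ is the $\ell^2$-norm on sites or on edges. The standard lattice version of \eqref{formal} is
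\begin{equation}\label{Gibbs}
d\rho_\theta(u)=\ZZ_\theta^{-1}\exp\bigg(-\frac12\|\nb u\|^2-\frac{(m\eps)^2}2\|u\|^2
+2(\mu\eps)^{2-\al}\sum_{x\in\Lambda}\cos(\be u_x-\theta)\bigg)du .
\end{equation}
We write $\jb{\,\cdot\,}_\theta$ for its expectation and $\bar u$ for the average of $u$ over $\Lambda$. Our first result establishes long-range order.

\begin{theorem}\label{THM:LRO}
Let $0<\be^2\le4\pi$ and $0<\dl\le\frac14$. There exists $r=r(\be,\dl)<\infty$ such that, whenever
\begin{equation}\label{regime}
\mu/m\ge r,\qquad mL\ge r,\qquad m\eps\le r^{-1},
\end{equation}
we have
\[
\rho_\pi\big(|\be\bar u-\pi|\le\dl\big)=\rho_\pi\big(|\be\bar u+\pi|\le\dl\big)\ge\tfrac12-\dl .
\]
\end{theorem}

For the Schwinger model, this says that the mean electric field is close to $\frac e2$ or to $-\frac e2$, with equal probabilities, however large the volume and however fine the lattice.

We next describe the consequences for the continuum theory on $\R^2$. Define the order parameter and the vacuum energy density by
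\[
\sigma=\limsup_{L\to\infty}\limsup_{N\to\infty}\big\langle(\be\bar u)^2\big\rangle_\pi^{1/2}
\qquad\text{and}\qquad
\EE_{L,N}(\theta)=-\frac1{L^2}\log\frac{\ZZ_\theta}{\ZZ_0}.
\]
By a \emph{limit point}, we mean a limit along a sequence with $L\to\infty$ and $\eps\to0$. This includes iterated limits in either order.

\begin{theorem}\label{THM:phase}
Let $0<\be^2\le4\pi$.

\smallskip\noindent
\textup{(i)} The order parameter $\sigma$ is a non-decreasing function of $\mu/m$ and tends to $\pi$ as $\mu/m\to\infty$. There exists $r_c\in(0,\infty)$ such that $\sigma=0$ for $\mu/m<r_c$ and $\sigma>0$ for $\mu/m>r_c$.

\smallskip\noindent
\textup{(ii)} Let $0<\dl\le\frac14$, and fix $m,\mu$ with $\mu/m\ge r(\be,\dl)$. In the range \eqref{regime}, the functions $\EE_{L,N}$ are precompact in $C(\R/2\pi\Z)$, and the measures $\rho_\theta$ are tight in $H^{-3}_{\rm loc}(\R^2)$, uniformly in $\theta$. Let $|\theta|<\pi$. The one-sided derivatives of every limit point $\EE$ satisfy
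\[
\big|\be^2m^{-2}\EE'_\pm(\theta)-\theta\big|\le\dl,
\]
and every limit point of $\rho_\theta$ is translation invariant, with $|\be\jb{u}-\theta|\le\dl$.

Consequently, $\EE$ is not differentiable at $\pi$. Subsequential limits of these measures as $\theta\uparrow\pi$ and as $\theta\downarrow\pi$ are distinct, with $\be\jb u$ within $\dl$ of $\pi$ and of $-\pi$, respectively.
\end{theorem}

Let us outline the proof of Theorem \ref{THM:LRO}. We run a Peierls argument on blocks of side comparable to $m^{-1}$. The chessboard estimate reduces it to large deviation bounds, and these can be transferred from $\theta=0$ to $\theta=\pi$ at the price of a fixed constant per block. At $\theta=0$, a correlation inequality decouples the blocks. What remains is a massless field interacting only in one disc, for which we must show that the average of $\be u$ near the boundary circle is close to $2\pi\Z$ with probability close to one. This is Proposition \ref{PROP:disc}, the main new estimate. Since $e^{i\be u}$ carries a unit charge, the expected cosine of this average is the ratio of the partition functions of a Coulomb gas with total charges $1$ and $0$. We bound this ratio from below by a quadratic variational problem.

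\begin{remark}
Several of our tools are classical. Lemma \ref{LEM:Gin} is a form of Ginibre's inequality \cite{Gin} and of its variant by Messager, Miracle-Sol\'e, and Pfister \cite{MMP}. Its use for the sine-Gordon model, as well as Lemma \ref{LEM:shift}\,(i), goes back to \cite{FP}. The combination of chessboard estimates with the Peierls argument is from \cite{FL,FILS}. The solution of the Coulomb gas at $\be^2=4\pi$ by Cauchy's determinant is due to Gaudin \cite{Gau}; see also \cite{CJ}. We do not use the infinite-volume results of \cite{BW,BMW}. The inequality $r_c>0$ comes from \cite{BB}; the new assertion in Theorem \ref{THM:phase}\,(i) is $r_c<\infty$.
\end{remark}

\begin{remark}
As in \cite{Col}, we work with the bosonized model throughout. We do not address the uniqueness of the limit points, the mass gap in the two phases, or the behavior at $r_c$, which is expected to be that of the critical Ising model \cite{BSBH}. Our comparison with free fermions requires $\be^2\le4\pi$.
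\end{remark}

\section{Correlation inequalities and imaginary Gaussian multiplicative chaos}

In this section, we collect the consequences of \eqref{rot} and the comparison principle used later. We write $\Phi=\be u-\theta$ and $\Phi(f)=\sum_xf_x\Phi_x$, and we set $\kk=m^2L^2/\be^2$. We denote by $Y$ the centered Gaussian field on $\Lambda$ with covariance $\be^2(-\Dl+(m\eps)^2)^{-1}$. Note that $\Var\bar Y=\kk^{-1}$. Constants may depend on $\be$.

\subsection{Shifts and comparison of Gibbs measures}

\begin{lemma}\label{LEM:shift}
Let $|\theta|\le\pi$.

\smallskip\noindent
\textup{(i)} For any $f\in\R^\Lambda$, we have $\jb{e^{\Phi(f)}}_0\le e^{\frac12\Var Y(f)}$.

\smallskip\noindent
\textup{(ii)} We have $\ZZ_\theta/\ZZ_0=e^{-\kk\theta^2/2}\jb{e^{-\kk\theta\bar\Phi}}_0$. For any $F\ge0$,
\begin{equation}\label{transfer}
\jb{F(\Phi)}_\theta=\frac{\jb{F(\Phi)e^{-\kk\theta\bar\Phi}}_0}{\jb{e^{-\kk\theta\bar\Phi}}_0}
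\le e^{\pi^2\kk}\jb{F(\Phi)^2}_0^{1/2}.
\end{equation}

\noindent
\textup{(iii)} For any $s\ge0$, we have $\rho_\theta(|\be\bar u|>\pi+s)\le2e^{-2\pi\kk s}$.
\end{lemma}

\begin{proof}
(i) Let $Z(H)=\E\exp\big(2(\mu\eps)^{2-\al}\sum_x\cos(Y_x+H_x)\big)$. By the Cameron-Martin formula, the left-hand side equals $e^{\frac12\Var Y(f)}Z(H)/Z(0)$ with $H_x=\E[Y_xY(f)]$. Expand $Z(H)$ in powers of $e^{\pm iH_x}e^{\pm iY_x}$. Each term is a non-negative number independent of $H$, multiplied by a phase which equals $1$ at $H=0$. Hence $Z(H)\le Z(0)$.

\smallskip\noindent
(ii) The identities follow by substituting $\be u=\Phi+\theta$ in \eqref{Gibbs}. The denominator in \eqref{transfer} is at least $1$ by symmetry and Jensen's inequality. For the numerator, use the Cauchy-Schwarz inequality and (i).

\smallskip\noindent
(iii) The density $p(y)$ of $\be\bar u$ is $e^{-\kk y^2/2}$ times a $2\pi$-periodic function. Thus $p(y)=e^{-2\pi\kk(y-\pi)}p(y-2\pi)$. Integrate over $y>\pi+s$, and treat $y<-\pi-s$ in the same way.
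\end{proof}

In the next lemma, covariances are ordered as quadratic forms.

\begin{lemma}\label{LEM:Gin}
Let $G$ be a finite-dimensional centered Gaussian vector, and let
\[
U(G)=\sum_ia_i\cos\ell_i(G),\qquad S(G)=\sum_jb_j\cos\ell'_j(G)
\]
be finite sums with $a_i,b_j\ge0$ and real linear forms $\ell_i,\ell_j'$. Suppose that we decrease the $a_i$ or increase the covariance of $G$. Then the ratio $\mathcal R=\E[e^{U-S}]/\E[e^{U+S}]$ does not decrease, and $\E[e^U\cos\ell(G)]/\E[e^U]$ does not increase for any real linear form $\ell$.
\end{lemma}

\begin{proof}
Let $G'$ be an independent copy of $G$. Then $-\partial_{a_i}\log\mathcal R$ is a positive multiple of
\[
\E\Big[\big(\cos\ell_i(G)-\cos\ell_i(G')\big)e^{U(G)+U(G')+S(G)-S(G')}\Big].
\]
The vectors $G^\pm=\frac12(G'\pm G)$ are independent and have the same law, and
\begin{align*}
\cos\ell(G)+\cos\ell(G')&=2\cos\ell(G^+)\cos\ell(G^-),\\
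\cos\ell(G)-\cos\ell(G')&=2\sin\ell(G^+)\sin\ell(G^-).
\end{align*}
Expanding the exponential gives a sum of terms $\E[F(G^+)F(G^-)]\ge0$. This proves the monotonicity in $a_i$.

A Gaussian vector with a larger covariance can be written as $G+Ag$, where $A$ is a matrix and $g$ is an independent standard Gaussian vector. By the first part, adding $sk^2\sum_i\cos(g_i/k)$ to $U(G+Ag)$ does not increase the ratio. As $k\to\infty$, this amounts to replacing $g$ by $g/\sqrt{1+s}$. Letting $s\to\infty$ proves the monotonicity in the covariance. For the last assertion, take $S=b\cos\ell$ and differentiate at $b=0$.
\end{proof}

\subsection{Reduction to the free fermion point}

Let $n\le N/4$ be a power of $2$, with $n=1$ if $\be^2=4\pi$. Partition $\Lambda$ into $n\times n$ squares, called \emph{cells}, indexed by the coarse torus $\Lambda'=\LL/(N/n)\Z^2$. Let $Y'$ be the centered Gaussian field on $\Lambda'$ with covariance
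\[
4\pi\big(-\Dl+(m\eps n)^2\big)^{-1}.
\]

\begin{lemma}\label{LEM:cell}
There is a centered Gaussian field $\psi$ on a cell, with $\sum_x\psi_x=0$, which has the following properties.

\smallskip\noindent
\textup{(i)} Let $\psi^b$, $b\in\Lambda'$, be independent copies of $\psi$, independent of $Y'$. Then the covariance of $Y$ is bounded above by that of the field equal to $Y'_b+\psi^b_x$ at the site $x$ of the cell $b$.

\smallskip\noindent
\textup{(ii)} There exist $c_*,C_*>0$, depending only on $\be$, such that $\M=n^{\al-2}\sum_xe^{i\psi_x}$ satisfies
\[
\E[\M]\ge c_*\qquad\text{and}\qquad\E\big[e^{2|\M|}\big]\le C_*.
\]
\end{lemma}

\begin{proof}
If $n=1$, take $\psi=0$. Otherwise $\be^2<4\pi$, and we define $\tau>0$ by $\be^2(1+\tau)=4\pi$. Regard a cell as a graph with free boundary. Let $\mathcal V$ be the span of the gradients of $x_1,x_2,x_1^2,x_2^2$ on its edges, and let $\Pi$ be the orthogonal projection onto $\mathcal V$. Choose mean-zero functions $p_i$ whose gradients form an orthonormal basis of $\mathcal V$. The components of $\nb p_i$ are affine, so $|\nb p_i|\le C/n$ and $|p_i|\le C$ pointwise. Set
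\[
\psi=\be\Big(\psi^0+\tau^{-1/2}\sum_ig_ip_i\Big),
\]
where $\psi^0$ is the mean-zero Gaussian free field of the cell and the $g_i$ are independent standard Gaussians, independent of $\psi^0$.

\smallskip\noindent
(i) We use Thomson's principle in the form
\[
\big(f,(-\Dl+M^2)^{-1}f\big)=\min\big\{\|J\|^2+M^{-2}\|k\|^2:\nb^*J+k=f\big\}.
\]
Given $f\in\R^\Lambda$, let $q_b=\sum_{x\in b}f_x$, and let $(J',k')$ be the minimizer for $q$ on $\Lambda'$ with $M=m\eps n$. Put $k=k'_b/n^2$ on the cell $b$. Define $\widetilde J$ to be $J'/n$ on the $n$ edges joining two adjacent cells, and interpolate linearly along rows (for horizontal edges) and columns (for vertical edges). Then $\nb^*\widetilde J+k=q_b/n^2$ on $b$, and $\|k\|=\|k'\|/n$. By convexity, $\|\widetilde J\|\le\|J'\|$. Moreover, the restriction of $\widetilde J$ to each cell belongs to $\mathcal V$.

Let $J_b$ be the flow of least energy inside $b$ with $\nb^*J_b=f-q_b/n^2$. The pair $(\widetilde J+\sum_bJ_b,k)$ is admissible for $f$, and
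\[
\Big\|\widetilde J+\sum_bJ_b\Big\|^2\le(1+\tau)\|J'\|^2+\sum_b\big(\|J_b\|^2+\tau^{-1}\|\Pi J_b\|^2\big).
\]
The term indexed by $b$ equals $\be^{-2}\Var\psi^b(f)$. Hence $\Var Y(f)\le\Var Y'(q)+\sum_b\Var\psi^b(f)$, as claimed.

\smallskip\noindent
(ii) Let $\hat\Dl(p)=4-2\cos p_1-2\cos p_2$. On $[-\pi,\pi]^2$, we have
\begin{equation}\label{symbol}
\hat\Dl(p)^{-1}\le|p|^{-2}+C.
\end{equation}
The eigenvalues of $-\Dl$ on the cell are $\hat\Dl(\pi j/n)$, $j\in\{0,\dots,n-1\}^2$. Thus the average of $\Var\psi^0_x$ over the cell is at most $\frac1{2\pi}\log n+C$. Jensen's inequality gives
\[
\E[\M]=n^{\al-2}\sum_xe^{-\frac12\Var\psi_x}\ge c_*.
\]

For the upper bound, we follow \cite[Section 2.2]{ORSW}. For a finite-dimensional Brownian motion $\mathsf W$ and a bounded measurable $F$, the Bou\'e-Dupuis formula \cite{BD} states that
\[
\log\E\big[e^{F(\mathsf W_1)}\big]=\sup_v\E\bigg[F\Big(\mathsf W_1+\int_0^1v\,dt\Big)-\frac12\int_0^1|v|^2dt\bigg],
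\]
where $v$ runs over progressively measurable drifts. We can write $\psi=A\mathsf W_1$ with $\|\nb Ah\|\le C|h|$ for all $h$. Therefore
\begin{equation}\label{BD}
\log\E\big[e^{2|\M|}\big]\le\E\sup_H\Big\{2\Big|n^{-2}\sum_x\Xi_xe^{iH_x}\Big|-c\|\nb H\|^2\Big\},
\qquad\Xi=n^\al e^{i\psi}.
\end{equation}
For $0\le j\le\log_2n$, let $P_j$ be the operator of averaging over dyadic squares of side $2^{-j}n$, and let $\|\cdot\|_*=n^{-1}\|\cdot\|$. By Poincar\'e's inequality and $|\nb e^{iH}|\le|\nb H|$, we have $\|(P_j-P_{j-1})e^{iH}\|_*\le C2^{-j}\|\nb H\|$. Hence
\[
\Big|n^{-2}\sum_x\Xi_xe^{iH_x}\Big|\le C\mathcal N(1+\|\nb H\|),
\qquad\mathcal N=\sum_j2^{-j}\|P_j\Xi\|_*,
\]
and \eqref{BD} is at most $C(1+\E[\mathcal N^2])$.

The effective resistance between $x$ and $y$ in the cell is at least that in $\Z^2$, which is $\frac1\pi\log(1+|x-y|)+O(1)$. It follows that $0\le\E[\Xi_x\overline{\Xi_y}]\le Cn^{2\al}(1+|x-y|)^{-2\al}$. Since $\al<1$, we obtain $\E\|P_j\Xi\|_*^2\le C2^{2\al j}$, and then $\E[\mathcal N^2]\le C$ by Minkowski's inequality.
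\end{proof}

\section{Pinning of circle averages}\label{SEC:3}

In this section, we study a massless field which interacts only in one disc. We regard $\LL$ as a subset of $\mathbb C$. Given a large integer $R$, let $B=\LL\cap[-8R,8R]^2$, and let $\phi$ be the centered Gaussian field with covariance $4\pi G_B$. Here $G_B$ is the inverse of $-\Dl$ with zero boundary condition outside $B$.

Given $0<\eta<1$, fix a smooth radial probability density $\varrho$, compactly supported in $\{1<|y|<1+\eta\}$. For $z\in\Z^2$, let
\[
D_z=\{x\in\LL:|x-z|<R\},
\]
and let $\om_z$ be the probability vector on $\LL$ proportional to $\varrho((\cdot-z)/R)$. In this section $z\in[-R,R]^2$, so that $D_z$ and the support of $\om_z$ lie in $[-3R,3R]^2$. With independent copies $\M_x$ of the variable $\M$ in Lemma \ref{LEM:cell}, independent of $\phi$, let $\jb{\,\cdot\,}_{z,t}$ be the normalized expectation with the weight
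\begin{equation}\label{discweight}
\exp\Big(2t\sum_{x\in D_z}\re\big(e^{i\phi_x}\M_x\big)\Big),\qquad t\ge0.
\end{equation}
The exponent is a sum of cosines with non-negative coefficients, so Lemma \ref{LEM:Gin} applies to it.

\begin{proposition}\label{PROP:disc}
There exist $R_0$ and $t_0$, depending only on $\eta$ and $\be$, such that
\[
\jb{\cos\phi(\om_z)}_{z,t}\ge1-4\eta
\]
whenever $R\ge R_0$ and $tR\ge t_0$.
\end{proposition}

The proof requires two lemmas. Below, $o(1)$ and $O(\cdot)$ refer to $R\to\infty$ with $\eta$ fixed, and are uniform in $z$ and $n$. For a finitely supported real function $q$ on $\LL$, set
\[
\HH(q)=-\sum_{x\ne y}q_xq_y\log|x-y|,
\]
where the sum is over ordered pairs. The first lemma compares $\phi$ with a field whose covariance is exactly logarithmic.

\begin{lemma}\label{LEM:log}
There is an absolute constant $C_0$ such that the following hold for large $R$.

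\smallskip\noindent
\textup{(i)} For any real $q$ supported in $D_z$, with $Q=\sum_xq_x$,
\begin{equation}\label{logcomp}
\tfrac12\Var\phi(q-Q\om_z)\le\HH(q)+Q^2(\log R+3\eta)+C_0\|q\|^2.
\end{equation}

\noindent
\textup{(ii)} For $z,z'\in\Z^2\cap[-R,R]^2$,
\[
\Var\phi(\om_z)\le C_0\qquad\text{and}\qquad\Var\phi(\om_z-\om_{z'})\le4|z-z'|/R+o(1).
\]
\end{lemma}

\begin{proof}
Let $f$ be supported in $B$, with $\sum_xf_x=0$, and let $J_0$ be the Bessel function. By domain monotonicity, \eqref{symbol}, and $J_0(y)=1+O(y^2)$,
\[
(f,G_Bf)\le\int_{[-\pi,\pi]^2}\frac{|\hat f(p)|^2}{\hat\Dl(p)}\frac{dp}{4\pi^2}
\le\int_{\R^2}\frac{|\hat f(p)|^2J_0(|p|/2)^2}{|p|^2}\frac{dp}{4\pi^2}+C\|f\|^2.
\]
The last integral is the Coulomb energy of the charges $f_x$ spread over circles of radius $\frac12$. By Newton's theorem, it equals $\frac1{2\pi}(\HH(f)+\|f\|^2\log2)$. Hence
\begin{equation}\label{neutral}
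\tfrac12\Var\phi(f)\le\HH(f)+C\|f\|^2.
\end{equation}

\noindent
(i) The support of $\varrho$ is at a positive distance from the unit disc. By Newton's theorem and the midpoint rule,
\[
\sum_y\om_z(y)\log|x-y|=\log R+c_\eta+O(R^{-2}),\qquad x\in D_z,
\]
where $c_\eta=\int\varrho(y)\log|y|\,dy\le\eta$. Newton's theorem also gives $\iint\varrho(x)\varrho(y)\log|x-y|\,dx\,dy\ge0$, so that $\HH(\om_z)\le-\log R+o(1)$. Since $\sum_x|q_x|\le CR\|q\|$, we obtain
\[
\HH(q-Q\om_z)\le\HH(q)+Q^2\big(\log R+2\eta+o(1)\big)+O(R^{-1})|Q|\,\|q\|.
\]
Now \eqref{logcomp} follows from \eqref{neutral} and $\|\om_z\|^2=O(R^{-2})$.

\smallskip\noindent
(ii) The first bound follows from the standard estimate $G_B(x,y)\le C\big(1+\log_+\frac R{1+|x-y|}\big)$, because $\varrho$ is a mixture of uniform measures on circles with radii in $[1,2]$.

For the second, let $\nu$ be the difference of the uniform probability measures on two circles of radius $b\ge1$ whose centers are at distance $d$. By Newton's theorem,
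\[
-\iint\log|x-y|\,d\nu(x)d\nu(y)\le2\log(b+d)-2\log b\le2d.
\]
This energy is convex on measures of total mass zero, so the same bound holds for the difference of two translates of $\varrho$. Passing to Riemann sums gives $\HH(\om_z-\om_{z'})\le2|z-z'|/R+o(1)$, and we conclude by \eqref{neutral}.
\end{proof}

The second lemma estimates the cost of adding one charge to a Coulomb gas in the disc. For $Q\in\{0,1\}$, define
\[
Z_Q=\sum_{\substack{q\in\{-1,0,1\}^{D_0}\\ \sum_xq_x=Q}}\lambda^{\|q\|^2}e^{-\HH(q)}.
\]

\begin{lemma}\label{LEM:det}
Fix $k\ge2$ and let $\lambda=\frac k{2\pi R}$. Then
\[
\liminf_{R\to\infty}\frac{Z_1}{RZ_0}\ge1-\frac1{2k-2}.
\]
\end{lemma}

\begin{proof}
Define a matrix $T$ on $D_0$ by $T_{yx}=\lambda/(y-x)$ for $y\ne x$ and $T_{xx}=0$. Let $\widetilde T$ be obtained from $T$ by adding a row, labeled $\infty$, all of whose entries equal $\sqrt{\lambda/R}$. Cauchy's identity
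\[
\Big|\det\Big(\frac1{y_i-x_j}\Big)\Big|=\frac{\prod_{i<j}|x_i-x_j||y_i-y_j|}{\prod_{i,j}|y_i-x_j|}
\]
and its limit as one $y_i$ tends to infinity show that
\begin{equation}\label{Cauchy}
Z_0+R^{-1}Z_1=\sum_{|I|=|J|,\ I\cap J=\varnothing}|\det\widetilde T_{I,J}|^2.
\end{equation}
Here $I\subset D_0\cup\{\infty\}$ and $J\subset D_0$. The positive charges are at $J$, the negative charges are at $I\setminus\{\infty\}$, and the terms with $\infty\notin I$ add up to $Z_0$. By the Cauchy-Binet formula, $Z_0\le\det(1+T^*T)$, and the sum in \eqref{Cauchy} without the constraint $I\cap J=\varnothing$ equals
\begin{equation}\label{rankone}
\det(1+\widetilde T^*\widetilde T)=(1+\gamma)\det(1+T^*T),
\qquad\gamma=\frac\lambda R\big(\ind,(1+T^*T)^{-1}\ind\big)=O(1).
\end{equation}

We claim that the constraint is negligible. Consider the skew-Hermitian matrix
\[
A=\begin{pmatrix}0&\widetilde T\\-\widetilde T^*&0\end{pmatrix}.
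\]
Its principal minor on $I\sqcup J$ is $|\det\widetilde T_{I,J}|^2$ if $|I|=|J|$, and zero otherwise. Choose $I\sqcup J$ with probability proportional to this minor. The probability that it contains a given set of indices is then the corresponding principal minor of
\[
A(1+A)^{-1}=A-A(1+A)^{-1}A.
\]
We have $\|(1+A)^{-1}\|\le1$, and every row and column of $A$ labeled by a site has squared norm $O(R^{-2}\log R)$. Also, $A$ vanishes on the $2\times2$ block given by the two copies of a site $x$. Hence $x\in I\cap J$ with probability $O(R^{-4}\log^2R)$, and $I\cap J=\varnothing$ with probability $1-o(1)$. Together with \eqref{Cauchy} and \eqref{rankone}, this yields
\[
\frac{Z_1}{RZ_0}\ge\gamma-o(1).
\]

It remains to bound $\gamma$. For any real vector $v$,
\[
\big(\ind,(1+T^*T)^{-1}\ind\big)\ge2(\ind,v)-\|v\|^2-\|Tv\|^2.
\]
Take $v_x=|x/R|^{k-2}$. For $0<|y|\le1$, integration over circles gives
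\[
\frac k{2\pi}\int_{|x|<1}\frac{|x|^{k-2}}{y-x}\,dx=\frac{|y|^k}y.
\]
The kernel is integrable, so Riemann sums give $|(Tv)_y|=|y/R|^{k-1}+o(1)$, uniformly on $D_0$. Therefore
\[
\liminf_{R\to\infty}\gamma\ge k\int_0^1\big(2s^{k-2}-s^{2k-4}-s^{2k-2}\big)s\,ds=1-\frac1{2k-2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{PROP:disc}]
Integrating out $\M_x$ in \eqref{discweight} produces, up to a constant factor, the weight $\prod_{x\in D_z}W(\phi_x)$, where
\[
W(s)=\sum_{j\in\Z}w_je^{ijs}\ \propto\ \E\big[e^{2t\re(e^{is}\M)}\big],\qquad w_0=1.
\]
In particular, $W>0$. All mixed moments of $\M$ and $\overline\M$ are non-negative. Expanding in $t$ and using Lemma \ref{LEM:cell}\,(ii), we find for $t\le1$ and $l\ge1$ that
\begin{equation}\label{w}
w_j=w_{-j}\ge0,\qquad w_1\ge\frac{c_*}{C_*}t,\qquad\sum_{|j|\ge l}w_j\le C_*t^l.
\end{equation}
Set $k=1+\eta^{-1}$, $\lambda=\frac k{2\pi R}$, and $t_0=\frac{kC_*e^{C_0}}{2\pi c_*}$, and let $R\ge t_0$. By Lemma \ref{LEM:Gin}, we may decrease $t$. By \eqref{w} and continuity, we may thus assume that $t\le t_0/R$ and $e^{-C_0}w_1=\lambda$.

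Next, we increase the covariance. Let $g$ be an independent centered Gaussian field on $D_z$ such that $\frac12\Var g(q)$ is the right-hand side of \eqref{logcomp} minus its left-hand side. Let $\xi$ be independent and uniform on $[0,2\pi]$, and put
\[
\Theta_x=\phi_x+g_x+\xi,\qquad X=\phi(\om_z)+\xi.
\]
Modulo $2\pi$, the variable $\xi$ is a limit in law of centered Gaussians. Hence Lemma \ref{LEM:Gin} gives
\begin{equation}\label{ratio}
\jb{\cos\phi(\om_z)}_{z,t}\ge\frac1{\mathcal D}\,\E\Big[\cos X\prod_{x\in D_z}W(\Theta_x)\Big],
\qquad\mathcal D=\E\prod_{x\in D_z}W(\Theta_x).
\end{equation}
Insert the Fourier series of $W$. For $Q\in\{0,1\}$, integration in $\xi$ fixes the total charge, and we get
\begin{equation}\label{gas}
\E\Big[e^{-iQX}\prod_{x\in D_z}W(\Theta_x)\Big]
=(e^{3\eta}R)^{-Q}\sum_{\substack{q\in\Z^{D_z}\\ \sum_xq_x=Q}}e^{-\HH(q)}\prod_xw_{q_x}e^{-C_0q_x^2}.
\end{equation}
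All terms are non-negative. Keeping those with $|q_x|\le1$ for all $x$, we see that the numerator in \eqref{ratio} is at least $e^{-3\eta}R^{-1}Z_1$.

We now show that multiple charges are negligible in $\mathcal D$. By \eqref{w}, the terms of \eqref{gas} with $Q=0$ and $|q_x|\ge2$ at a given site $x$ add up to
\begin{equation}\label{double}
\E\Big[\big(2w_2\cos2\Theta_x+O(R^{-3})\big)\prod_{y\ne x}W(\Theta_y)\Big],\qquad w_2=O(R^{-2}).
\end{equation}
Let $B_x\subset B$ be a square centered at $x$, of side comparable to $R^{1/4}$. Since $W=1+O(R^{-1})$, the product of any collection of the factors with $y\in B_x$ is $1+O(R^{-1/2})$, deterministically. Conditionally on $g$, $\xi$, and $\phi$ outside $B_x$, the variable $\Theta_x$ is Gaussian with variance $4\pi G_{B_x}(x,x)$, which tends to infinity. The conditional mean of $\cos2\Theta_x$ is therefore $o(1)$, uniformly. As $W>0$, we conclude that \eqref{double} is $o(R^{-2})\mathcal D$.

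Summing over $x$ gives $Z_0=(1-o(1))\mathcal D$. By Lemma \ref{LEM:det}, the right-hand side of \eqref{ratio} is at least $e^{-3\eta}(1-\frac\eta2)-o(1)$, which exceeds $1-4\eta$ for large $R$.
\end{proof}

\section{Long-range order and the phase transition}

In this final section, we first turn Proposition \ref{PROP:disc} into estimates for $\rho_\theta$, $|\theta|\le\pi$. We then prove Theorems \ref{THM:LRO} and \ref{THM:phase}.

\subsection{Chessboard estimates}

Fix a smooth function $\chi:\R^2\to[0,1]$, equal to $1$ on $[-3,3]^2$ and supported in $(-7,7)^2$. Choose $a>0$ such that $|\Dl\chi(\cdot/R)|\le a^2R^{-2}$ on $\LL$ for all $R\ge1$. Suppose that $n$ and $R$ are powers of $2$, with $n=1$ if $\be^2=4\pi$, and that
\begin{equation}\label{scales}
a\le m\eps nR<2a,\qquad N\ge32nR.
\end{equation}
We set $t=(\mu\eps n)^{2-\al}$. For a function $f$ on the coarse torus $\Lambda'$, we write $\Phi(f)$ and $Y(f)$ for its pairing with the cell averages of $\Phi$ and $Y$. In particular, we define
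\[
X_z=\Phi(\om_z),\qquad z\in\Z^2/(N/n)\Z^2.
\]
The average of $X_z$ over all $z$ is $\bar\Phi$.

Tile $\Lambda'$ by $K=(N/(16nR))^2$ translates $B_1,\dots,B_K$ of $B$, called \emph{blocks}. Given a function $F\ge0$ of the values of $\Phi$ in the cells of $B$, let $\vartheta_jF$ be its copy in $B_j$, obtained by successive reflections in the sides of the blocks. Set
\[
\mathfrak z(F)=\Big\langle\prod_{j=1}^K\vartheta_jF\Big\rangle_\theta^{1/K}.
\]
The measure $\rho_\theta$ is a nearest-neighbor ferromagnet, so it is reflection positive with respect to lines passing between sites. The number of blocks in each direction is even. The chessboard estimate \cite{FL,FILS} therefore states that, for any $J\subset\{1,\dots,K\}$ and any such functions $F_j$,
\begin{equation}\label{chess}
\Big\langle\prod_{j\in J}\vartheta_jF_j\Big\rangle_\theta\le\prod_{j\in J}\mathfrak z(F_j).
\end{equation}
By \eqref{scales}, we have $\kk/K\le(32a)^2/\be^2$. Hence \eqref{transfer} gives
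\begin{equation}\label{totheta0}
\mathfrak z(F)\le C_1\Big\langle\prod_{j=1}^K\vartheta_jF^2\Big\rangle_0^{1/(2K)},
\end{equation}
where $C_1$ depends only on $\be$.

\begin{lemma}\label{LEM:bad}
\textup{(i)} Let $f\neq0$ be a real function on $\Lambda'$ supported in $[-3R,3R]^2$, and let $V=\Var\phi(f)$. Then
\[
\mathfrak z\big(\ind_{\{\Phi(f)>1\}}\big)\le C_1e^{-1/(4V)}\qquad\text{and}\qquad\jb{\Phi(f)^2}_\theta\le CV.
\]

\noindent
\textup{(ii)} Let $h>0$ and $0<\dl_0\le1$. Suppose that $e^{4h\eta}(1+2\eta e^{2h})\le2$, and that $R\ge R_0$ and $tR\ge t_0$ as in Proposition \ref{PROP:disc}. Then, for $z\in\Z^2\cap[-R,R]^2$,
\[
\mathfrak z\big(\ind_{\{\dist(X_z,2\pi\Z)>\dl_0\}}\big)\le2C_1e^{-h(1-\cos\dl_0)/2}.
\]
\end{lemma}

\begin{proof}
We first decouple the blocks. Let $\chi_j$ be the translate of $\chi(\cdot/R)$ to $B_j$. For $v\in\R^{\Lambda'}$, we have the localization identity
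\[
\|\nb(\chi_jv)\|^2=\sum_{\{x,y\}\text{ edge}}\chi_j(x)\chi_j(y)(v_x-v_y)^2-\sum_xv_x^2\chi_j(x)\Dl\chi_j(x).
\]
By \eqref{scales}, it gives $\sum_j\|\nb(\chi_jv)\|^2\le\|\nb v\|^2+(m\eps n)^2\|v\|^2$. If each $f_j$ is supported in $\{\chi_j=1\}$, then
\[
2\sum_j(f_j,v)-\|\nb v\|^2-(m\eps n)^2\|v\|^2
\le\sum_j\big[2(f_j,\chi_jv)-\|\nb(\chi_jv)\|^2\big]\le\sum_j(f_j,G_{B_j}f_j).
\]
Taking the supremum over $v$, we obtain
\begin{equation}\label{decouple}
\Var Y'\Big(\sum_jf_j\Big)\le\sum_j\Var\phi^j(f_j),
\end{equation}
where the $\phi^j$ are independent copies of $\phi$ in the blocks $B_j$.

\smallskip\noindent
(i) Let $f_j$ be the reflected copies of $f$. By Lemma \ref{LEM:cell}\,(i) and \eqref{decouple}, $\Var Y(\sum_jf_j)\le KV$. Lemma \ref{LEM:shift}\,(i) and \eqref{totheta0} then give
\[
\mathfrak z\big(e^{s\Phi(f)}\big)\le C_1e^{s^2V},\qquad s\in\R.
\]
The first bound follows by taking $s=1/(2V)$. The second follows from \eqref{chess} with $s=\pm V^{-1/2}$.

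\smallskip\noindent
(ii) Let $z_j$ be the reflected copies of $z$, and let $S=h\sum_j\cos X_{z_j}$. By Lemma \ref{LEM:Gin}, none of the following three operations decreases the ratio $\jb{e^{-S}}_0/\jb{e^S}_0$.

First, replace $Y$ by the field in Lemma \ref{LEM:cell}\,(i). The interaction becomes $2t\sum_b\re(e^{iY'_b}\M_b)$, and $X_{z_j}$ becomes $Y'(\om_{z_j})$, since each $\psi^b$ has sum zero. Second, remove the interaction outside $\bigcup_jD_{z_j}$. All remaining terms involve $Y'$ only on $\bigcup_j\{\chi_j=1\}$. Third, replace $Y'$ on this set by the independent fields $\phi^j$, as allowed by \eqref{decouple}.

The resulting ratio is a product of $K$ ratios for the model of Section \ref{SEC:3}, which are equal by symmetry. With $\Upsilon=1-\cos\phi(\om_z)\in[0,2]$, and using $\jb{e^S}_0\le e^{hK}$, we get
\[
\Big\langle e^{h\sum_j(1-\cos X_{z_j})}\Big\rangle_0
\le e^{2hK}\frac{\jb{e^{-S}}_0}{\jb{e^S}_0}
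\le\bigg(\frac{\jb{e^{h\Upsilon}}_{z,t}}{\jb{e^{-h\Upsilon}}_{z,t}}\bigg)^K.
\]
Proposition \ref{PROP:disc} says that $\jb\Upsilon_{z,t}\le4\eta$. By convexity, the last numerator is at most $1+2\eta e^{2h}$ and the denominator is at least $e^{-4h\eta}$. The right-hand side is thus at most $2^K$. We conclude by Markov's inequality and \eqref{totheta0}.
\end{proof}

\subsection{Peierls argument}

\begin{proof}[Proof of Theorem \ref{THM:LRO}]
Let $\dl_0,p\in(0,1)$ be small, to be fixed at the end in terms of $\be$ and $\dl$. We choose the other parameters in the following order. First take $s\le\dl_0^2$, a negative power of $2$, and then $h>0$, such that
\begin{equation}\label{choice}
45s^{-2}C_1\max\Big\{e^{-1/(20s)},\,2e^{-h(1-\cos\dl_0)/2}\Big\}\le p.
\end{equation}
Next, take $\eta$ as in Lemma \ref{LEM:bad}\,(ii), and $R_0,t_0$ as in Proposition \ref{PROP:disc}. Enlarge $R_0$ so that it is a power of $2$, $sR_0\ge1$, and Lemma \ref{LEM:log}\,(ii) holds for $R\ge R_0$ with the error $o(1)$ at most $s$.

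Let $\ell$ be the power of $2$ with $a\le m\eps\ell<2a$. If $r$ is large, \eqref{regime} implies $\ell\ge R_0$ and $N\ge32\ell$. Set
\[
(n,R)=(1,\ell)\quad\text{if }\be^2=4\pi,\qquad\quad(n,R)=(\ell/R_0,R_0)\quad\text{if }\be^2<4\pi.
\]
In both cases, \eqref{scales} holds and
\[
tR\ge(a\mu/m)^{2-\al}R^{\al-1}\ge(ar)^{2-\al}R_0^{\al-1}\ge t_0
\]
for large $r$. Hence Lemma \ref{LEM:bad} applies.

Consider the overlapping blocks $v+B$ in $\Lambda'$, with $v\in2R\Z^2$. They split into $64$ tilings, and \eqref{chess} holds for each of them by translation invariance. The \emph{grid} of $v$ is $sR\Z^2\cap(v+[-R,R]^2)$. Call $v$ \emph{good} if
\[
\dist(X_z,2\pi\Z)\le\dl_0\qquad\text{and}\qquad|X_z-X_{z'}|\le1
\]
for all points $z$ and all nearest neighbors $z,z'$ of its grid. Otherwise, call $v$ \emph{bad}. If $v$ is good, then all the $X_z$ on its grid are within $\dl_0$ of the same multiple of $2\pi$. Adjacent grids intersect, so this multiple is constant along any nearest-neighbor path of good points.

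The event that $v$ is bad is a union of at most $5(2/s+1)^2\le45s^{-2}$ events of the two types in Lemma \ref{LEM:bad}. For those of the first type, $V\le5s$ by Lemma \ref{LEM:log}\,(ii). Among any $k$ points $v$, at least $k/64$ belong to the same tiling. By \eqref{chess} and \eqref{choice},
\begin{equation}\label{Peierls}
\rho_\pi(k\text{ given points are all bad})\le p^{k/64}.
\end{equation}

Cut the torus of the points $v$ open into a square grid. Suppose that $0$ and $v$ are not joined by a path of good points. Then either one of them is bad, or they are separated in the square by a $*$-connected set of bad points, that is, a set which is connected when diagonal steps are allowed; see \cite{Tim}. The smallest rectangle containing such a separating set either contains $0$ or $v$, or joins two opposite sides of the square. In all cases, for some $k\ge1$, there is a $*$-connected set of $k$ bad points within $\ell^\infty$-distance $k$ of $0$ or of $v$, in grid units. The number of such sets is at most $C^k$. By \eqref{Peierls}, if $p$ is small enough in terms of $\dl_0$, then for every $v$,
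\[
\rho_\pi(0\text{ and }v\text{ are not joined by a path of good points})\le\sum_{k\ge1}C^kp^{k/64}\le\dl_0^2.
\]

By Lemmas \ref{LEM:bad}\,(i) and \ref{LEM:log}\,(ii), we have $\jb{X_z^2}_\pi\le C$. Here and below, $C$ depends only on $\be$. The Cauchy-Schwarz inequality thus gives
\[
\jb{\dist(X_0,2\pi\Z)}_\pi\le C\dl_0,\qquad\jb{|X_z-X_0|}_\pi\le C\dl_0\quad\text{for }z\in sR\Z^2.
\]
Any other $z\in\Z^2$ is within distance $sR$ of some $z'\in sR\Z^2$. The same two lemmas and translation invariance give $\jb{|X_z-X_{z'}|}_\pi\le C\sqrt s\le C\dl_0$. Averaging over all $z$, we obtain
\[
\jb{\dist(\be\bar u-\pi,2\pi\Z)}_\pi\le C\dl_0.
\]
Fix $\dl_0$ with $C\dl_0\le\dl^2$. With probability at least $1-\dl$, the variable $\be\bar u$ is then within $\dl$ of an odd multiple of $\pi$. By Lemma \ref{LEM:shift}\,(iii), we also have $|\be\bar u|\le\pi+1$ with probability at least $1-\dl$, if $r$ is large. The symmetry $u\mapsto-u$ completes the proof.
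\end{proof}

\begin{proof}[Proof of Theorem \ref{THM:phase}]
(i) The measure \eqref{Gibbs} depends on $m,\mu,L$ only through $mL$ and $\mu L$, so $\sigma$ is a function of $\mu/m$. At $\theta=\pi$, it is a ferromagnet with an even single-site measure. The second Griffiths inequality \cite{Gin} then states that $u_xu_y$ and $u_w^2$ have non-negative covariance for all sites $x,y,w$. Hence $\jb{\bar u^2}_\pi$ is non-increasing in $m$, and $\sigma$ is non-decreasing in $\mu/m$. Lemma \ref{LEM:shift}\,(iii) gives $\sigma\le\pi$, and Theorem \ref{THM:LRO} gives $\sigma\to\pi$ as $\mu/m\to\infty$.

For small $\mu/m$, we use \cite[Theorem 1.1]{BB}, which covers $\be^2<6\pi$ and both signs of the cosine. It states that, if $\mu/m$ is small enough in terms of $\be$ and $mL\ge1$, then $\rho_\pi$ satisfies a logarithmic Sobolev inequality with constant at least $m^2/2$, uniformly as $\eps\to0$. The resulting Poincar\'e inequality is
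\[
\Var_{\rho_\pi}(F)\le\frac2{m^2\eps^2}\sum_x\big\langle(\partial F/\partial u_x)^2\big\rangle_\pi.
\]
Thus $\jb{\bar u^2}_\pi\le2(mL)^{-2}$, and $\sigma=0$. This proves (i).

\smallskip\noindent
(ii) Let $P(\theta)=\kk^{-1}\log\jb{e^{-\kk\theta\bar\Phi}}_0$. This function is even and convex, and $0\le P(\theta)\le\theta^2/2$ on $\R$ by Lemma \ref{LEM:shift}\,(i). By Lemma \ref{LEM:shift}\,(ii), for $|\theta|\le\pi$,
\[
\EE_{L,N}(\theta)=\frac{m^2}{\be^2}\Big(\frac{\theta^2}2-P(\theta)\Big),\qquad P'(\theta)=\theta-\be\jb{\bar u}_\theta.
\]
In particular, the functions $\EE_{L,N}$ are uniformly Lipschitz and vanish at $0$, so they are precompact. For $0\le\theta<\pi$, Theorem \ref{THM:LRO} gives
\[
P(\theta)-P(\pi)=\kk^{-1}\log\big\langle e^{\kk(\pi-\theta)(\be\bar u-\pi)}\big\rangle_\pi
\ge-\dl(\pi-\theta)-\kk^{-1}\log4.
\]
By convexity and evenness,
\begin{equation}\label{saw}
\big|\be\jb{\bar u}_\theta-\theta\big|=|P'(\theta)|\le\dl+\frac{\log4}{\kk(\pi-|\theta|)},\qquad|\theta|<\pi.
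\end{equation}
Since $\kk\to\infty$, every limit of $P$ is convex and $\dl$-Lipschitz on $[-\pi,\pi]$. This proves the bound on $\EE'_\pm$.

For tightness, we repeat the proof of Lemma \ref{LEM:bad}\,(i) for a function $f$ on $\Lambda$ supported in the cells of one block, now using $\Var Y(\sum_jf_j)\le K\be^2(m\eps)^{-2}\|f\|^2$. This shows that $\jb{(\int ug\,dx)^2}_\theta\le Cm^{-2}\|g\|_{L^2}^2$ for every $g$ supported in a square of side $a/m$, uniformly in $L$, $N$, and $\theta$. Hence $u$ has uniformly bounded second moments in $H^{-2}_{\rm loc}(\R^2)$, and its laws are tight in $H^{-3}_{\rm loc}(\R^2)$.

The limit points are translation invariant, since $\rho_\theta$ is invariant under $\eps\Z^2$. The second moment bound allows us to pass to the limit in the mean of $u$, so \eqref{saw} gives $|\be\jb u-\theta|\le\dl$. The same moment bound holds for the limit points, uniformly in $\theta$, and allows us to let $\theta\to\pm\pi$ along subsequences. The final assertions follow from the $2\pi$-periodicity in $\theta$.
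\end{proof}

\end{document}
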